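\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\mz}{\mathfrak{z}}
\newcommand{\mL}{\mathfrak{L}}
\newcommand{\prim}{\mathfrak{p}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
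\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Bases of Riemannian Submersions from Lie Groups]{Finiteness of the Bases of Riemannian Submersions from Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in each dimension, the simply connected bases of Riemannian submersions from compact Lie groups with bi-invariant metrics are free torus quotients of finitely many manifolds. In particular, only finitely many of them have vanishing second Betti number. Nothing is assumed about the group, the fibers, or the volume of the base. This extends Totaro's finiteness theorem from biquotients to arbitrary Riemannian submersions. It follows that infinitely many of the nonnegatively curved $7$-manifolds of Grove and Ziller are not the base of a Riemannian submersion from any compact Lie group with a bi-invariant metric.
\end{abstract}

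\maketitle

%-----------------------------------------------------------------
\section{Introduction}

By O'Neill's formula, the base of a Riemannian submersion from a compact Lie group with a bi-invariant metric has nonnegative sectional curvature. The standard examples are the biquotients, where the fibers are the orbits of a free isometric action. One would like to know how much more can be obtained when no action is assumed.

Grove asked for the structure of all such submersions~\cite[Problem 5.4]{Gro}. Munteanu settled the case of one-dimensional fibers~\cite{M}. Totally geodesic fibers were studied by Ranjan~\cite{Ra} and by Munteanu and Tapp~\cite{MT}, and Speran\c{c}a's preprint~\cite{Sp} gives a proof that they are cosets, up to isometry. In general the fibers need not be orbits, by the examples of Kerin and Shankar~\cite{KS}. Recently Lin, Mendes and Radeschi proved that the fibers are always real algebraic and have basic mean curvature~\cite{LMR}.

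For biquotients there is a strong restriction on the base. Totaro proved that only finitely many $2$-connected manifolds of each dimension are biquotients~\cite[Theorem 4.9]{To1}. His proof rests on the classification of homomorphisms between compact Lie groups, which is not available for a general submersion. Our main result is that finiteness holds nevertheless. We call a connected manifold a \emph{base} if, with some metric, it is the target of a Riemannian submersion from some compact Lie group with a bi-invariant metric.

\begin{theorem}\label{main}
For each $n$ there is a finite set $\mathcal{E}_n$ of closed simply connected manifolds with $b_2=0$ which has the following property. Every simply connected base $B$ of dimension $n$ is diffeomorphic to the quotient of a member of $\mathcal{E}_n$ by a free action of a torus of dimension $b_2(B)$. In particular, only finitely many simply connected $n$-manifolds with $b_2=0$ are bases, up to diffeomorphism.
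\end{theorem}

The torus is needed, as the Aloff--Wallach spaces $SU(3)/S^1$ show. The conclusion has the same form as the finiteness theorem of Petrunin and Tuschmann~\cite{PT}, but theirs requires a two-sided curvature bound, which we do not have. By composing submersions, the theorem also covers Riemannian submersions from compact symmetric spaces, normal homogeneous spaces and normal biquotients.

Grove and Ziller constructed metrics of nonnegative curvature on all $S^3$-bundles over $S^4$~\cite{GZ}. Let $P_j$ denote the principal $S^3$-bundle over $S^4$ with Euler number $j\geq 1$.

\begin{cor}\label{GZcor}
Only finitely many of the nonnegatively curved manifolds $P_j$ are bases. On the other hand, whenever $24$ divides $j$, there is a smooth fiber bundle $Spin(8)\times S^3\ra P_j$.
\end{cor}

So the obstruction is geometric. Theorem~\ref{main} is a consequence of three results about the submersions themselves. The first bounds the group.

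\begin{theorem}\label{reduce}
Let $\pi:G\ra B$ be a Riemannian submersion from a compact connected Lie group with a bi-invariant metric onto a simply connected $n$-manifold. Then the universal cover of $G$ contains a product $G'$ of at most $n$ of its compact simple factors, each of rank at most $2n^2$, such that the induced map $G'\ra B$ is a Riemannian submersion for a suitable metric on $B$.
\end{theorem}

The second concerns a fixed group. Call two submersions \emph{equivalent} if they differ by diffeomorphisms of the total spaces and of the bases.

\begin{theorem}\label{fixed}
Let $G$ be a simply connected compact Lie group. Up to equivalence, there are only finitely many submersions $\pi:G\ra B$ with connected fibers and $b_2(B)=0$ which are Riemannian for some bi-invariant metric.
\end{theorem}

The third says that $b_2(B)$ is always accounted for by a group action.

\begin{theorem}\label{lift}
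Let $G$ be a simply connected compact Lie group with a bi-invariant metric, let $\pi:G\ra B$ be a Riemannian submersion with connected fibers, and let $r=b_2(B)$. Then $\pi$ factors as $G\ra E\ra B$, where $G\ra E$ is a Riemannian submersion with connected fibers, $b_2(E)=0$, and $E\ra B$ is the quotient by a free isometric action of $T^r$.
\end{theorem}

We do not obtain the explicit classification which Grove's problem ultimately asks for. In particular, we do not determine $\mathcal{E}_n$, nor decide whether every base is diffeomorphic to a biquotient.

%-----------------------------------------------------------------
\section{Holonomy Jacobi fields in a compact Lie group}\label{S:jacobi}

In this section, we show that holonomy Jacobi fields are bounded, and deduce that a basic field stays in one adjoint orbit along each fiber.

Let $G$ be a compact connected Lie group with a bi-invariant metric and Lie algebra $\mg$. Let $\pi:G\ra B$ be a Riemannian submersion with connected fibers $F_b$. Write $n=\dim B>0$ and $k=\dim F_b$. We identify $TG$ with $G\times\mg$ by left translation, and let $\Hor\subset G\times\mg$ denote the horizontal bundle. For $\xi\in T_bB$ and $p\in F_b$, the horizontal lift of $\xi$ at $p$ is denoted $X_p$. A function on $G$ is \emph{basic} if it is constant on each fiber.

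Let $\mz$ be the centralizer of $X\in\mg$. The Jacobi fields along $t\mapsto pe^{tX}$ are
$$J(t)=\Ad_{e^{-tX}}a-b+tz,\qquad a,b\in\mg,\ z\in\mz$$
(compare~\cite[Section 5]{MT}). Such a field is bounded exactly when $z=0$, and we then denote it by $J_{a,b}$. The space of Jacobi fields carries the symplectic form $\sigma(J,K)=\lb J,K'\rb-\lb J',K\rb$, where the prime is the covariant derivative. Since $J_{a,b}'(0)=-\frac12[X,a+b]$, we have
\begin{equation}\label{sigma}
\sigma(J_{a,b},J_{\tilde a,\tilde b})=\lb[X,a],\tilde a\rb-\lb[X,b],\tilde b\rb.
\end{equation}
We extend $\lb\,,\rb$ and $\sigma$ complex-bilinearly, and regard Jacobi fields as entire functions of $t$.

An \emph{exponential polynomial} is a finite sum $\sum q_\nu(t)e^{i\nu t}$ with polynomial coefficients $q_\nu$ and real \emph{frequencies} $\nu$. Suppose that a quotient of two exponential polynomials is entire and has no zeros. By Hadamard's factorization theorem it has the form $ce^{wt}$, and comparing exponents gives:
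\begin{equation}\label{hadamard}
\text{the quotient is $ce^{i\beta t}$, where $\beta$ is a difference of two frequencies.}
\end{equation}
If the quotient is also real on $\R$, then it is constant.

\begin{lem}\label{positive}
Let $\Lambda$ be a real space of Jacobi fields on which $\sigma$ vanishes. Then no nonzero element of $\Lambda\otimes\C$ vanishes at a non-real value of $t$.
\end{lem}
\begin{proof}
In a parallel frame the Jacobi equation is $J''+\kappa^2J=0$, where $\kappa$ is the nonnegative square root of $-\frac14\ad_X^2$. If $J(t_0)=0$, then $J(t)=\kappa^{-1}\sin(\kappa(t-t_0))e$ for some $e\in\mg_\C$. The field $\bar J(t)=\overline{J(\bar t)}$ also lies in $\Lambda\otimes\C$. Evaluating at $t_0$,
$$0=\sigma(J,\bar J)=-i\lb e,\kappa^{-1}\sinh(2\kappa\operatorname{Im}t_0)\bar e\rb.$$
The operator on the right is definite when $t_0\notin\R$, so $e=0$.
\end{proof}

Now let $(p,X)\in\Hor$, and let $W$ be the $k$-dimensional space of holonomy Jacobi fields along $pe^{tX}$. These are the variational fields of the families $qe^{tX_q}$, with $q$ moving in the fiber. As usual, we identify tangent vectors of $TG$ with Jacobi fields.

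\begin{lem}\label{tangent}
The tangent space of $\Hor$ at $(p,X)$ is the $\sigma$-orthogonal complement $W^\perp$, which contains $W$. For every $t\in\C$, evaluation at $t$ is injective on $W\otimes\C$ and maps $W^\perp\otimes\C$ onto $\mg_\C$.
\end{lem}
\begin{proof}
The restriction to $\Hor$ of the symplectic form of $TG\cong T^*G$ is the pull-back of the symplectic form of $TB$, and $W$ is the kernel of the differential of $\Hor\ra TB$. So $W\subset T\Hor\subset W^\perp$, and the last two spaces have the same dimension. Nonzero holonomy fields do not vanish for real $t$, and Lemma~\ref{positive} covers the other values. The complex Jacobi fields which vanish at $t$ form a Lagrangian subspace $\Lambda_t$. Taking complements in $(W\otimes\C)\cap\Lambda_t=0$ gives the surjectivity.
\end{proof}

Part (1) of the next proposition says that the mean curvature is basic. This is a special case of~\cite[Theorem B]{LMR}. We give a short proof, which like theirs recovers the mean curvature from the focal points.

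\begin{prop}\label{basic}
Let $\xi\in T_bB$.
\begin{enumerate}
\item For each $t\in\R$, the holonomy map $p\mapsto pe^{tX_p}$ has constant Jacobian on $F_b$.
\item Every holonomy Jacobi field is bounded on $\R$.
\item The vectors $X_p$, for $p\in F_b$, lie in a single adjoint orbit.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $J_1,\dots,J_k\in W$ with orthonormal initial values, so that the Jacobian is $v_p(t)=|J_1\wedge\dots\wedge J_k|(t)$. Let $Y_1,\dots,Y_n$ be the Jacobi fields which vanish at $0$ and whose initial derivatives lift a fixed orthonormal basis of $T_bB$. The $J_i$ and $Y_j$ together span an isotropic space. So their determinant $D_p(t)$ is an exponential polynomial with only real zeros. Choose its sign so that $D_p(t)=t^n+\cdots$. The $Y_j$ project to Jacobi fields of $B$ which do not depend on $p$. Hence $D_p/D_q=v_p/v_q$ on $\R$, for $p,q\in F_b$. This quotient therefore has no zeros or poles in $\C$, and it equals $1$ by~\eqref{hadamard}. This proves (1). It follows that $v_p(t)$ is a ratio of volumes of two fibers, so it is bounded.

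For (2), choose a basis of $W$ such that $J_1,\dots,J_m$ have linearly independent linear parts $tz_1,\dots,tz_m$, while $J_{m+1},\dots,J_k$ are bounded. Then
$$J_1\wedge\dots\wedge J_k=t^mQ(t)+O(|t|^{m-1}),\qquad Q=z_1\wedge\dots\wedge z_m\wedge J_{m+1}\wedge\dots\wedge J_k.$$
The parallel fields $z_i$ and the fields $J_{m+1},\dots,J_k$ span an isotropic space. They are linearly independent. Indeed, if $z=\sum c_iz_i$ lies in $W$, then $0=\sigma(z,\sum c_iJ_i)=|z|^2$. By Lemma~\ref{positive}, $Q$ is not identically zero. Since $Q$ is almost periodic and $v_p$ is bounded, $m=0$.

For (3), let $p(s)$ be a curve in $F_b$ and write $X(s)=X_{p(s)}$. At $s=0$ the corresponding holonomy field is
$$\Ad_{e^{-tX}}\dot p+\int_0^t\Ad_{e^{-uX}}\dot X\,du.$$
It is bounded only if $\dot X$ is orthogonal to $\mz$, that is, tangent to the adjoint orbit. So every invariant polynomial is constant along $X(s)$, and these polynomials separate the orbits.
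\end{proof}

\begin{cor}\label{factors}
Suppose $G=G'\times G''$ is a metric product of groups, and write $X_p=X_p'+X_p''$. Then $|X_p'|$ and $|X_p''|$ are constant along each fiber. Consequently, $\pi$ is still Riemannian after the metrics of the two factors are rescaled independently, for a suitable metric on $B$.
\end{cor}
\begin{proof}
The first claim follows from Proposition~\ref{basic}(3). For the second, a submersion is Riemannian for some metric on the base exactly when each pulled-back covector has constant length along its fiber.
\end{proof}

By a \emph{polynomial} on $G$ we mean a matrix coefficient of a finite-dimensional complex representation. Equivalently, it is a regular function on the complexification $G_\C$, or a finite sum of eigenfunctions of the Laplacian $\Delta$. Let $\Av$ denote averaging over the fibers, which is the orthogonal projection onto the basic functions. By Proposition~\ref{basic}(1), $\Delta$ preserves the basic functions, so it commutes with $\Av$. As in~\cite{LMR}, it follows that $\Av$ preserves polynomials, and that the algebra $\mA$ of basic polynomials is dense in $C^\infty(B,\C)$. In particular, finitely many basic polynomials embed $B$, and $\Hor$ is real-analytic.

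%-----------------------------------------------------------------
\section{Bounding the group in terms of the base}

In this section, we prove Theorem~\ref{reduce}. Totaro simplifies a biquotient by discarding each factor on which the acting group is transitive~\cite{To1}. The following lemma is our substitute for that step.

\begin{lem}\label{discard}
Suppose $G=G'\times G''$ is a metric product, and that $\pi$ maps $G'\times\{g\}$ onto $B$ for every $g\in G''$. Then $\pi|_{G'}$ is a Riemannian submersion for a suitable metric on $B$.
\end{lem}
\begin{proof}
By Corollary~\ref{factors}, $q(\xi)=|X_p'|^2$ is a well-defined quadratic form on $TB\cong T^*B$. The covector dual to $X_p'$ is the pull-back of $\xi$ to a slice $G'\times\{g\}$. So if $q$ is positive definite, then $\pi|_{G'}$ is a Riemannian submersion for the metric dual to $q$.

Suppose instead that $q(\xi)=0$ for some nonzero $\xi\in T_bB$. Then at every point of $F_b$, the vector $X_p$ is tangent to $G''$ and orthogonal to $F_b$. So the projection $F_b\ra G''$ has no regular points. By Sard's theorem it misses some $g\in G''$, and then $b\notin\pi(G'\times\{g\})$.
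\end{proof}

Surjectivity can be detected by homotopy theory.

\begin{lem}\label{onto}
Let $G'$ be a simply connected compact Lie group, and let $B$ be a closed simply connected rationally elliptic manifold. If a map $f:G'\ra B$ is surjective on the odd rational homotopy groups, then $f$ is surjective.
\end{lem}
\begin{proof}
Replace $f$ by a fibration $\tilde G\ra B$ with fiber $F'$. The even rational homotopy groups of $G'$ vanish. So $F'$ is a nilpotent space whose rational homotopy is finite-dimensional and lies in odd degrees. Its rational homology is therefore finite-dimensional; let $m$ be its top degree. The Serre spectral sequence gives $H_{n+m}(\tilde G;\Q)\neq0$, where $n=\dim B$. It also shows that the part of $\tilde G$ over $B\setminus\{b\}$ has no rational homology in degree $n+m$. If $f$ missed $b$, then the homotopy equivalence $G'\ra\tilde G$ would factor through this part.
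\end{proof}

Now let $\pi:G\ra B$ be as in Theorem~\ref{reduce}, with $n\geq 2$. The fibers are connected because $B$ is simply connected. After passing to a finite cover, $G=G'\times T$, where $G'$ is simply connected and $T$ is a torus. If some $X_p$ is tangent to $T$, then it is central, so by Proposition~\ref{basic}(3) it is constant along the fiber $F$. The closed $1$-form $\lb X_p,\cdot\rb$ then vanishes on $F$. Since $\pi_1(F)\ra\pi_1(G)$ is onto, this form is exact, and $X_p=0$. So the form $q$ in the proof of Lemma~\ref{discard} is definite, and we can discard $T$. From now on, $G$ is a product of simply connected simple groups.

The ring $H_*(\Omega G;\Z)$ is commutative, torsion-free and finitely generated~\cite{Bo}, and $F$ is a finite complex. So the Serre spectral sequence of the principal fibration $\Omega G\ra\Omega B\ra F$ shows that
\begin{equation}\label{fg}
H_*(\Omega B;\Z)\text{ is a finitely generated module over }H_*(\Omega G;\Z).
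\end{equation}
By the Milnor--Moore theorem, $H_*(\Omega B;\Q)$ is the enveloping algebra of $\mL=\pi_*(\Omega B)\otimes\Q$. By~\eqref{fg} and the Poincar\'e--Birkhoff--Witt theorem, the cokernel of $\pi_*(\Omega G)\otimes\Q\ra\mL$ is finite-dimensional and lies in odd degrees. In particular, $B$ is rationally elliptic. For an elliptic $n$-manifold, the degrees of a basis of the odd rational homotopy sum to at most $2n-1$, and those of the even rational homotopy sum to at most $n$ (see~\cite[Section 32]{FHT}). Hence
\begin{equation}\label{FH}
\dim\mL_{\mathrm{even}}\leq n,\qquad \mL_{2j}=0\text{ for }j\geq n,\qquad b_2(B)\leq n/2.
\end{equation}

Choose a prime $\ell$ with $n<\ell\leq2n$, and let $R=\Z_{(\ell)}$. We use the following theorem of Scott~\cite[Theorem A]{Sc}. For a finite simply connected complex of dimension $n$ and an odd prime $\ell\geq n$, the loop space homology with coefficients in $\Z_{(\ell)}$, modulo torsion, is the enveloping algebra of its Lie algebra of primitive elements. Thus
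$$\mU:=H_*(\Omega B;R)/\text{torsion}=U\prim,$$
where $\prim$ is an $R$-lattice in $\mL$.

\begin{lem}\label{large}
Let $K$ be a simply connected simple compact group of rank greater than $2n^2$. For every map $K\ra B$, the induced homomorphism $\varphi:H_*(\Omega K;R)\ra\mU$ sends all elements of positive degree into $\ell\,\mU$.
\end{lem}
\begin{proof}
First let $K=SU(N)$. The argument in this case applies to any map between the $\ell$-localizations. Recall that $H_*(\Omega K;R)=R[\beta_1,\dots,\beta_{N-1}]$, where $\beta_j$ has degree $2j$ and the series $\beta(t)=1+\sum\beta_jt^j$ is group-like modulo $t^N$. The coefficients $s_j$ of $\log\beta(t)$ are rationally primitive, and have coefficients in $R$ when $j<\ell$. So the elements $y_j=\varphi(s_j)$ commute, lie in $\prim$ for $j<n$, and vanish for $j\geq n$ by~\eqref{FH}. We have
$$\varphi(\beta(t))=\exp\Big(\sum_{j<n}y_jt^j\Big)\mod t^N.$$
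If $y_i\in\ell\prim$, then $\exp(\pm y_it^i)\in1+\ell\,\mU[[t]]$, because $\ell^m/m!\in\ell R$ for $m\geq1$. So it suffices to prove that every $y_j$ lies in $\ell\prim$.

Otherwise, let $j$ be the first index for which this fails. Then $\exp(\sum_{i\geq j}y_it^i)$ has coefficients in $\mU$ modulo $t^N$. Notice that $\ell j\leq 2n(n-1)<N$. The coefficient of $t^{\ell j}$ is $y_j^\ell/\ell!$, plus monomials with fewer than $\ell$ factors, whose denominators are prime to $\ell$. Hence $y_j^\ell\in\ell\,\mU$. But $y_j$ has even degree and belongs to a basis of $\prim$. So $y_j^\ell$ belongs to a Poincar\'e--Birkhoff--Witt basis of $\mU$, which is a contradiction.

The rank of $K$ exceeds $8$, so the remaining groups are $Sp(m)$, $Spin(2m+1)$ and $Spin(2m)$. At an odd prime, the first two are retracts of $SU(2m)$ and $SU(2m+1)$ respectively, and $Spin(2m)\simeq Spin(2m-1)\times S^{2m-1}$ (see~\cite{Ha}). The first case applies to the retractions. The ring $H_*(\Omega S^{2m-1};R)$ is generated by a primitive element of degree $2m-2$, which maps to zero by~\eqref{FH}.
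\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce}]
Let $G_0$ be the product of the simple factors of rank at most $2n^2$. By~\eqref{fg} and Lemma~\ref{large}, $\mU/\ell\,\mU$ is finitely generated over $H_*(\Omega G_0;R)$. By Nakayama's lemma, applied in each degree, so is $\mU$. Tensoring with $\Q$ and arguing as before, we find that $\pi_*(\Omega G_0)\otimes\Q$ maps onto $\mL_{\mathrm{even}}$. By~\eqref{FH}, the same holds for a product $G'$ of at most $n$ simple factors of $G_0$. Write $G=G'\times G''$. The restrictions of $\pi$ to the slices $G'\times\{g\}$ are homotopic to one another, so they are all surjective by Lemma~\ref{onto}. Now apply Lemma~\ref{discard}.
\end{proof}

%-----------------------------------------------------------------
\section{Submersions have bounded degree}\label{S:degree}

In this section, $G$ is simply connected and the fibers of $\pi:G\ra B$ are connected. We describe $\pi$ by a polynomial differential form, and bound its degree in terms of $G$ alone. A form is called polynomial if its coefficients in a left-invariant coframe are polynomials.

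If a simple factor of $G$ is everywhere tangent to the fibers, then $\pi$ factors through the quotient by it. So we assume that there is no such factor. By analyticity, the horizontal vectors which have a nonzero component in every simple factor are then dense in $\Hor$.

Choose real basic polynomials with $d\rho_1\wedge\dots\wedge d\rho_n\neq0$. Since $G$ is simply connected, the ring of polynomials is a unique factorization domain whose units are the nonzero constants. Dividing by the greatest common divisor of the coefficients, we obtain a real polynomial $n$-form $\omega$ whose zero set $Z\subset G_\C$ has codimension at least $2$. Let
$$\Hor_\C=\{(z,X)\in(G_\C\setminus Z)\times\mg_\C\mid\omega(z)\wedge\lb X,\cdot\rb=0\}.$$
Since $\omega$ is decomposable, this is a vector bundle over the connected manifold $G_\C\setminus Z$.

\begin{lem}\label{form}
The form $\omega$ has no zeros on $G$, and its kernel is the vertical distribution. Along each horizontal geodesic, the $k$-vector $*\omega$ dual to $\omega$ is a constant multiple of $J_1\wedge\dots\wedge J_k$, where the $J_i$ are a basis of $W$.
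\end{lem}
\begin{proof}
Near any point of $G$, we can write $\omega=\phi\eta$, where $\phi$ is holomorphic and $\eta$ is a nowhere zero wedge product of differentials of basic polynomials. A zero of $\phi$ would put a hypersurface inside $Z$. This proves the first claim, and shows that $\Hor$ is a real form of $\Hor_\C$.

By Lemma~\ref{tangent}, the map $\Hor_\C\times\C\ra G_\C$ given by $(z,X,t)\mapsto ze^{tX}$ is a submersion near $\Hor\times\C$. There the preimage of $Z$ has codimension at least $2$. Its projection to $\Hor_\C$ is a countable union of complex submanifolds of positive codimension, so it meets $\Hor$ in a null set. Thus for almost every $(p,X)\in\Hor$, the entire complex geodesic $pe^{tX}$ avoids $Z$.

The wedge product $J_1\wedge\dots\wedge J_k$ has no zeros in $\C$, by Lemma~\ref{tangent}. So along such a geodesic, the ratio of $*\omega$ to this product is an entire quotient of exponential polynomials with no zeros. It is real on $\R$, so it is constant by~\eqref{hadamard}. The remaining geodesics follow by continuity.
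\end{proof}

Fix a maximal torus and a Weyl chamber. Write a polynomial as $f=\sum f_\mu$, where $f_\mu(g)=\tr(M_\mu\rho_\mu(g))$ and $\rho_\mu$ is the irreducible representation with highest weight $\mu$. Our convention is that a vector $\lambda$ in the chamber acts on the $\mu$-weight space by $i\mu(\lambda)$. Define
$$\deg_\lambda f=\max\{\mu(\lambda)\mid f_\mu\neq0\}.$$
We say that $X\in\mg$ has \emph{type} $\lambda$ if it is conjugate to $\lambda$. In this case all frequencies of $f(pe^{tX})$ are at most $\deg_\lambda f$. The next lemma says that horizontal geodesics attain this bound.

\begin{lem}\label{top}
Every $(p,X)$ in a dense subset of $\Hor$ lies on a connected analytic submanifold $S\subset\Hor$, consisting of vectors of a single type $\lambda$, with the following property. For every nonzero polynomial $f$, the coefficient of $e^{i(\deg_\lambda f)t}$ in $f(qe^{tY})$ does not vanish identically for $(q,Y)\in S$.
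\end{lem}
\begin{proof}
On an open dense subset of $\Hor$, the type stays locally in one open face of the chamber, and is an analytic map of locally constant rank. Let $(p,X)$ lie in this subset, and let $S$ be a small piece of the level set through it. The tangent space of $G\times\Ad_G\lambda$ consists of the bounded Jacobi fields. So the tangent space of $S$ consists of the bounded fields in $W^\perp$. After conjugating, we may assume $X=\lambda$.

Let $\tilde S\subset G\times G$ be the preimage of $S$ under $(u,w)\mapsto(uw^{-1},\Ad_w\lambda)$. The geodesic associated to $(u,w)$ is $ue^{t\lambda}w^{-1}$. So the tangent space of $\tilde S$ at $(p,e)$ is $\{(a,b)\mid J_{a,b}\in W^\perp\}$. Let $\mm=[\lambda,\mg]$. The right side of~\eqref{sigma} defines a symplectic form on $\mm\oplus\mm$. By Proposition~\ref{basic}(2), every element of $W$ has the form $J_{a,b}$. The $\mm$-components of these pairs form a real isotropic subspace $W_0\subset\mm\oplus\mm$, and
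$$T\tilde S=(\mz\oplus\mz)\oplus W_0^\perp.$$

Let $\mn^\pm\subset\mm\otimes\C$ be the sums of the root spaces with $\pm\alpha(\lambda)>0$, and let $N^\pm$ be the corresponding subgroups of $G_\C$. The subspace $\mn^+\oplus\mn^-$ is Lagrangian. For a nonzero $x=(a,b)$ in it,
$$\sigma(x,\bar x)=i\sum_\alpha|\alpha(\lambda)|\left(|a_\alpha|^2+|b_\alpha|^2\right)\neq0.$$
So it meets $W_0\otimes\C$ trivially. Taking complements,
\begin{equation}\label{span}
(T\tilde S\otimes\C)+(\mn^+\oplus\mn^-)=\mg_\C\oplus\mg_\C.
\end{equation}

The coefficient in question is
$$C(u,w)=\sum_{\mu(\lambda)=\deg_\lambda f}\tr\left(M_\mu\rho_\mu(u)\Pi_\mu\rho_\mu(w)^{-1}\right),$$
where $\Pi_\mu$ is the projection onto the eigenspace of $\lambda$ with eigenvalue $i\mu(\lambda)$. This function is holomorphic on $G_\C\times G_\C$, and invariant under right multiplication by $N^+\times N^-$. It is not zero, because the endomorphism spaces of the $\rho_\mu$ are inequivalent irreducible representations of $G\times G$. By~\eqref{span}, it cannot vanish on $\tilde S$.
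\end{proof}

\begin{prop}\label{bound}
There is a finite-dimensional space $\mathcal{P}$ of polynomial forms, depending only on $G$, with the following property. If a submersion from $G$ has connected fibers and is Riemannian for some bi-invariant metric, then its vertical distribution is the kernel of a nowhere zero decomposable form in $\mathcal{P}$.
\end{prop}
\begin{proof}
There are finitely many ways to divide out simple factors, so we keep the assumption made at the start of this section. Let $f$ be a coefficient of $\omega$, and suppose $f_\mu\neq0$. The frequencies of a Jacobi field along $pe^{tX}$ are at most the operator norm $\|\ad_X\|$. By Lemma~\ref{form}, the frequencies of $f$ along a horizontal geodesic are therefore at most $k\|\ad_X\|$. By Lemma~\ref{top} and continuity,
$$\mu(\lambda)\leq k\|\ad_\lambda\|$$
whenever $\lambda$ is the type of a horizontal vector.

Choose such a type $\lambda=\sum\lambda_i$ with a nonzero component in each simple factor. By Corollary~\ref{factors}, we may rescale the factors. This does not change $\omega$, and it replaces $\lambda$ by $\sum c_i\lambda_i$ with arbitrary $c_i>0$. Letting all but one of the $c_i$ tend to zero gives $\mu(\lambda_i)\leq k\|\ad_{\lambda_i}\|$ for each $i$. In a simple Lie algebra, the angle between two vectors of the closed Weyl chamber is bounded away from $\pi/2$. So each component of $\mu$ is bounded in terms of $G$.
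\end{proof}

%-----------------------------------------------------------------
\section{Finiteness for a fixed group}

In this section, we prove Theorem~\ref{fixed}. By Corollary~\ref{factors}, we may fix the bi-invariant metric. We also fix $n=\dim B$. Since $G$ is $2$-connected, the fiber $F$ satisfies $\pi_1(F)\cong\pi_2(B)$. So $b_2(B)=0$ if and only if $\pi_1(F)$ is finite.

Consider the $n$-forms $s\in\mathcal{P}$ which are nowhere zero and decomposable on $G$, and whose kernel is tangent to a Riemannian foliation $\mF_s$. These are semialgebraic conditions on the $1$-jet of $s$ at each point of the real algebraic set $G$. By the Tarski--Seidenberg theorem, such forms make up a semialgebraic subset of $\mathcal{P}$. It is therefore a finite union of connected smooth submanifolds~\cite{BCR}. Let $\Sigma$ be one of them.

Call $s\in\Sigma$ \emph{stable} if the leaves of $\mF_s$ are the fibers of a submersion $\pi_s:G\ra B_s$ and have finite fundamental group. By Proposition~\ref{bound}, Theorem~\ref{fixed} follows from:

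\begin{prop}
If one point of $\Sigma$ is stable, then every point is stable, and the submersions $\pi_s$ are all equivalent.
\end{prop}
\begin{proof}
The foliations $\mF_s$ together form a smooth foliation of $G\times\Sigma$. Suppose that $s$ is stable, and let $F$ be a leaf of $\mF_s$. The holonomy group of $F\times\{s\}$ is finite. It preserves the $\Sigma$-coordinate of a transversal, and acts trivially on the slice over $s$. So its elements have unipotent differentials and finite order, and hence are trivial. By the Reeb stability theorem, $F\times\{s\}$ has a saturated neighborhood which is a product. Since $G$ is compact, the set of stable points is open.

Let $O$ be a component of this set. The leaves in $G\times O$ are the fibers of a proper submersion onto a manifold $\mathcal{B}$, and $\mathcal{B}\ra O$ is a proper submersion. By Ehresmann's argument, the $\pi_s$ with $s\in O$ are all equivalent. It remains to prove that $O$ is closed in $\Sigma$.

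We first claim that $\vol(B_s)$ is constant on $O$. The averaging operators $\Av_s$ restrict to a continuous family of projections on each eigenspace of $\Delta$, so their ranks there are constant. Thus the spectrum of $\Delta$ on basic functions does not depend on $s$. On basic functions, $\Delta$ acts as the Laplacian of $B_s$ plus a first-order term. So the claim follows from Weyl's law.

Now let $s_i\in O$ converge to $s\in\Sigma$. The O'Neill tensors converge, so the manifolds $B_{s_i}$ have uniformly bounded curvature. They also have bounded diameter and constant volume. By Cheeger's lemma~\cite{Ch}, their injectivity radii are at least some $\epsilon>0$. Let $D_{s'}(p)$ be the exponential image of the ball of radius $\epsilon$ in the horizontal space of $\mF_{s'}$ at $p$. After shrinking $\epsilon$, these are embedded discs transverse to $\mF_{s'}$, for all $p$ and all $s'$ near $s$. The map $\pi_{s_i}$ is injective on $D_{s_i}(p)$, so each leaf of $\mF_{s_i}$ meets this disc at most once.

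The same is true for $s$. Indeed, a leafwise path joining two distinct points of $D_s(p)$ would persist, and join two distinct points of $D_{s_i}(p)$ for large $i$. So the leaves of $\mF_s$ are compact with trivial holonomy, which means that they are the fibers of a submersion. Let $F$ be the leaf through $p$. For large $i$, the holonomy in $G\times\Sigma$ along each of finitely many generators of $\pi_1(F)$ fixes $(p,s_i)$, since the leaf through this point meets $D_{s_i}(p)$ only once. So that leaf is a graph over $F$, and $\pi_1(F)$ is finite. Hence $s$ is stable, and $s\in O$.
\end{proof}

%-----------------------------------------------------------------
\section{Lifting a submersion to a torus bundle}

In this section, we prove Theorem~\ref{lift}. We keep the assumptions and notation of Section~\ref{S:degree}. For a polynomial $f$, let $\bar f$ be the polynomial which is its complex conjugate on $G$. Call $f\neq0$ \emph{semibasic} if $f\bar f$ is basic. The coordinates along the torus will be the arguments of semibasic polynomials.

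Our first task is to construct such polynomials. The Morse theory below is modeled on Kempf and Ness~\cite{KN}, and the use of Hodge theory follows~\cite{To2}.

\begin{lem}\label{units}
Every divisor of a nonzero basic polynomial is semibasic. Moreover, there are a fiber $F$ and semibasic polynomials $f_1,\dots,f_r$, nonzero on $F$, such that the maps $f_j/|f_j|:F\ra S^1$ represent a basis of $H^1(F;\Z)$.
\end{lem}
\begin{proof}
Let $\Phi:G_\C\ra\C^m$ be a tuple of real basic polynomials which embeds $B$ and generates the fraction field $\mathcal{K}$ of $\mA$. Let $Y$ be the Zariski closure of its image. Suppose a rational function $g/h$ is algebraic over $\mathcal{K}$. It takes finitely many values on a general fiber of $\pi$, so it is basic, and it equals $\Av(g\bar h)/\Av(h\bar h)$. Thus $\mathcal{K}$ is algebraically closed in the function field of $G_\C$. It follows that the general fiber $L_y=\Phi^{-1}(y)$ is smooth and connected, of dimension $k$. By resolution of singularities, over a smooth Zariski open set $Y_0\subset Y$ the $L_y$ are the complement of a relative normal crossing divisor $D$ in a smooth projective family $\bar L_y$. The set $\Phi^{-1}(Y_0)$ misses $Z$, by the first paragraph of the proof of Lemma~\ref{form}.

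\emph{Step 1: the topology of $L_y$.} The function $u(pe^{iX})=|X|^2$ is a strictly plurisubharmonic exhaustion of $G_\C$ (see~\cite{LS}). Its derivative at $z=pe^{iX}$ in a left-invariant direction $V\in\mg_\C$ is $2\operatorname{Im}\lb X,V\rb$. So $z\in L_y$ is critical for $u|_{L_y}$ exactly when $(z,X)\in\Hor_\C$. The holomorphic map $(z,X,t)\mapsto\omega(ze^{tX})\wedge\lb X,\cdot\rb$ vanishes on $\Hor\times\R$, and hence on $\Hor_\C\times\C$. Taking $t=\pm i$, we see that $z$ is critical exactly when $X$ is horizontal at $p$.

For $\xi\in T_bB$, let $F_\xi=\{pe^{iX_p}\mid p\in F_b\}$. By analytic continuation along geodesics, $\Phi$ is constant on $F_\xi$. So the critical set of $u|_{L_y}$ is a union of manifolds $F_\xi$, each of real dimension $k$. The Hessian contains $TF_\xi$ in its kernel. By strict plurisubharmonicity, it is positive definite on $i\,TF_\xi$. Thus each $F_\xi$ is a nondegenerate manifold of local minima. Since $L_y$ is connected, there is exactly one of them, and $L_y$ deformation retracts onto it. The vector $\xi=\xi(y)$ depends continuously on $y\in Y_0$. So the local system $H^1(L_y;\Z)$ is pulled back from $B$, and it is trivial because $B$ is simply connected.

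\emph{Step 2: units on $L_y$.} For $b$ in an open dense subset of $B$, the point $y=\Phi(b)$ lies in $Y_0$. In this case $L_y$ retracts onto $F_b$, so complex conjugation acts trivially on $H^1(L_y;\C)$. Choose a smooth projective compactification to which conjugation extends. Its first cohomology injects into that of $L_y$, and conjugation interchanges $H^{1,0}$ and $H^{0,1}$. So its first Betti number is zero. This number does not depend on the compactification, so $b_1(\bar L_y)=0$ for all $y\in Y_0$.

It follows that a homologically trivial divisor on $\bar L_y$ is principal. Also, taking residues identifies $H^1(L_y;\Z)$ with the group of homologically trivial divisors supported on $D\cap\bar L_y$. So $H^1(L_y;\Z)$ is the group of regular units on $L_y$ modulo constants. If $y=\Phi(b)$ and $g$ is such a unit, then $g\bar g$ is positive on $F_b$. Its class is therefore zero, and it is constant.

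A nonzero basic polynomial is a nonzero constant on a general $L_y$, so its divisors are units there. This proves the first claim of the lemma.

\emph{Step 3: extending the units.} Fix a class in the trivial local system $H^1(L_y;\Z)$. Its residues are invariant under monodromy, so they define a divisor supported on $D$ which is principal on each $\bar L_y$. By the seesaw theorem, this divisor is principal after $Y_0$ is shrunk. We obtain a rational function on $G_\C$ whose restriction to a general $L_y$ is a unit in the given class. Write it as $g/h$ with $g$ and $h$ coprime. Then $g$ and $h$ are themselves units on a general $L_y$. So $g\bar h$ is semibasic, and on $G$ it has the same argument as $g/h$. Apply this to a basis of $H^1(F;\Z)$, which has rank $r$ because $\pi_1(F)\cong\pi_2(B)$.
\end{proof}

Write $\Gamma(f,g)=\lb\nabla f,\nabla g\rb=\frac12(\Delta(fg)-f\Delta g-g\Delta f)$. Fix $S$ and $\lambda$ as in Lemma~\ref{top}, such that $\lambda$ has a nonzero component in each simple factor, and write $\deg=\deg_\lambda$. The polynomials of bounded degree form finite-dimensional spaces, and only the constants have degree at most $0$. We also have
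\begin{equation}\label{degrees}
\deg(fg)=\deg f+\deg g,\qquad \deg\Delta f\leq\deg f,\qquad \deg\Av f\leq\deg f.
\end{equation}
The first of these follows from Lemma~\ref{top}, since a product of nonzero analytic functions on $S$ is nonzero. The second is clear. For the third, Proposition~\ref{basic} shows that $(\Av f)(pe^{tX_p})$ is the average of $f(qe^{tX_q})$ over the fiber, and that all $X_q$ have the same type. So along the geodesics from $S$, the frequencies of $\Av f$ are at most $\deg f$, and Lemma~\ref{top} applies again.

\begin{lem}\label{module}
Let $f$ be semibasic, and let $M_f$ be the space of polynomials $g$ such that $g\bar f$ is basic. Then the elements of $M_f$ have no common zero on $G$, and $\Delta M_f\subset M_f$.
\end{lem}
\begin{proof}
Write $M=M_f$. Its nonzero elements are semibasic by Lemma~\ref{units}. We first show that
\begin{equation}\label{gamma}
\Gamma(\mA,M)\subset M.
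\end{equation}
Let $g\in M$ be nonzero on $F_b$, let $\xi\in T_bB$, and put $g_p(t)=g(pe^{tX_p})$. The entire function $g_p(t)\overline{g_p(\bar t)}$ does not depend on $p\in F_b$. So the zeros of the $g_p$ lie in a fixed discrete set. By Hurwitz's theorem and the connectedness of $F_b$, the zeros and their multiplicities are independent of $p$. By~\eqref{hadamard}, $g_p/g_q=ce^{i\beta t}$. Here $\beta$ depends continuously on $p$, and lies in a countable set by Proposition~\ref{basic}(3). So $\beta=0$. Hence $X_p(g)/g(p)$ is constant on $F_b$, which proves~\eqref{gamma}.

Let $I$ be the span of the products $g\bar h$ with $g,h\in M$. This is a nonzero ideal of $\mA$, and by~\eqref{gamma} it is preserved by $\Gamma(a,\cdot)$ for each $a\in\mA$. By analyticity, its zero set in $B$ is invariant under the gradient flows of real basic polynomials. These gradients span $TB$, so the zero set is empty. This proves the first claim.

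Next we show that the elements of $I$ have no common factor. Their greatest common divisor is $c=g_0\bar g_0$, where $g_0$ is the greatest common divisor of $M$. So $c$ is basic by Lemma~\ref{units}, and it is positive on $G$. Since $\Gamma(a,\cdot)$ preserves $I$, the polynomial $c$ divides $\Gamma(a,c)$. By~\eqref{degrees}, the vector field $\nabla\log c$ therefore maps $\mA$ to itself without raising degrees. Its flow $\phi_s$ preserves a finite-dimensional space of functions containing $c$, and acts on it by isometries of the supremum norm. So $c\circ\phi_s$ is almost periodic in $s$. It is also nondecreasing in $s$, so it is constant. Thus $\nabla c=0$, and $c$ is constant.

Finally, for nonzero $g\in M$, consider
$$\psi=\frac{\Delta g}{g}-\Av\Big(\frac{\Delta g}{g}\Big),$$
defined on the fibers where $g\neq0$. Any two choices of $g$ differ by a basic factor, so by~\eqref{gamma} the function $\psi$ does not depend on $g$. For nonzero $g,h\in M$,
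$$g\bar h\,\psi=\bar h\Delta g-\Av(\bar h\Delta g).$$
The right side is a polynomial of degree at most $\deg(g\bar h)$. Since the products $g\bar h$ have no common factor, $\psi$ is a polynomial. By~\eqref{degrees} its degree is at most $0$, so it is constant. Its fiber averages vanish, so $\psi=0$. Thus $\Delta g/g$ is basic, which means that $\Delta g\in M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
Let $f_1,\dots,f_r$ be as in Lemma~\ref{units}. By Lemma~\ref{module}, near any fiber we can choose nonvanishing $g_j\in M_{f_j}$. Let $\theta_j$ be the argument of $g_j$. A different choice changes $\theta_j$ by a basic function. These changes are the transition functions of a principal $T^r$-bundle $E\ra B$, and the local maps $(\pi,\theta_1,\dots,\theta_r)$ define a lift $\hat\pi:G\ra E$. On every fiber of $\pi$, the forms $d\theta_j/2\pi$ represent a basis of the first integral cohomology.

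By~\eqref{gamma}, $\Gamma(a,\theta_j)$ is basic whenever $a$ is basic. Since $g_ig_j\in M_{f_if_j}$, Lemma~\ref{module} shows that $\Gamma(g_i,g_j)/(g_ig_j)$ is basic. Its real part is
$$\Gamma(\log|g_i|,\log|g_j|)-\Gamma(\theta_i,\theta_j),$$
so $\Gamma(\theta_i,\theta_j)$ is basic too. Consequently, the Gram matrix of the vertical parts of the $\nabla\theta_j$ is constant on each fiber. It is nonsingular, because no nontrivial combination of the $d\theta_j$ vanishes on an entire fiber. So $\hat\pi$ is a submersion. The inner products of the gradients of its local coordinates depend only on the point of $B$. Hence $\hat\pi$ is Riemannian for a $T^r$-invariant metric on $E$, whose quotient is the given metric on $B$.

The fibers of $\hat\pi$ are those of the submersions $(\theta_1,\dots,\theta_r):F_b\ra T^r$. The group $\pi_1(F_b)$ is abelian, and the induced map to $\Z^r$ is its quotient by the torsion subgroup. So these fibers are connected with finite fundamental group. Therefore $E$ is simply connected and $b_2(E)=0$.
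\end{proof}

%-----------------------------------------------------------------
\section{Finiteness in each dimension}

In this section, we assemble the previous results.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal{E}_n$ be the set of diffeomorphism classes of simply connected bases with $b_2=0$ and dimension at most $3n/2$. Restricting a submersion to the identity component, we can always assume that the group is connected. By Theorem~\ref{reduce}, each member of $\mathcal{E}_n$ is the base of a Riemannian submersion from one of finitely many simply connected groups. So $\mathcal{E}_n$ is finite by Theorem~\ref{fixed}.

Let $B$ be a simply connected base of dimension $n$. By Theorem~\ref{reduce}, we can take the group to be simply connected. By Theorem~\ref{lift}, $B=E/T^r$, where $r=b_2(B)$ and $E$ is a simply connected base with $b_2(E)=0$. By~\eqref{FH}, $\dim E=n+r\leq3n/2$. So $E\in\mathcal{E}_n$.
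\end{proof}

\begin{proof}[Proof of Corollary~\ref{GZcor}]
The manifold $P_j$ is $2$-connected, and $H^4(P_j;\Z)=\Z/j$. So the first claim follows from Theorem~\ref{main}.

For the second, pull $P_j$ back by the Hopf map $\nu:S^7\ra S^4$. The result is classified by the image in $\pi_7(BS^3)=\Z/12$ of the class $(j\iota)\circ\nu=j\nu\pm\binom j2[\iota,\iota]$, where $\iota$ generates $\pi_4(S^4)$. This image vanishes when $24$ divides $j$. The pull-back is then $S^7\times S^3$, and it fibers over $P_j$ with fiber $S^3$. Composing with $Spin(8)\times S^3\ra S^7\times S^3$ gives the required bundle.
\end{proof}

%-----------------------------------------------------------------
\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Bo} R. Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. \textbf{5} (1958), 35--61.

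\bibitem{Ch} J. Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. \textbf{92} (1970), 61--74.

\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Math. 205, Springer, 2001.

\bibitem{Gro} K. Grove, \emph{Geometry of, and via, symmetries}, in: Conformal, Riemannian and Lagrangian geometry, Univ. Lecture Ser. 27, Amer. Math. Soc., 2002, 31--53.

\bibitem{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. \textbf{152} (2000), 331--367.

\bibitem{Ha} B. Harris, \emph{On the homotopy groups of the classical groups}, Ann. of Math. \textbf{74} (1961), 407--413.

\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{KS} M. Kerin and K. Shankar, \emph{Riemannian submersions from simple, compact Lie groups}, M\"unster J. Math. \textbf{5} (2012), 25--40.

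\bibitem{LS} L. Lempert and R. Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. \textbf{290} (1991), 689--712.

\bibitem{LMR} S. Lin, R. Mendes and M. Radeschi, \emph{Manifold submetries from compact homogeneous spaces}, arXiv:2512.16606.

\bibitem{M} M. Munteanu, \emph{One-dimensional metric foliations on compact Lie groups}, Michigan Math. J. \textbf{54} (2006), 25--32.

\bibitem{MT} M. Munteanu and K. Tapp, \emph{On totally geodesic foliations and doubly ruled surfaces in a compact Lie group}, Proc. Amer. Math. Soc. \textbf{139} (2011), 4121--4135. Section numbers refer to arXiv:0910.3844.

\bibitem{PT} A. Petrunin and W. Tuschmann, \emph{Diffeomorphism finiteness, positive pinching, and second homotopy}, Geom. Funct. Anal. \textbf{9} (1999), 736--774.

\bibitem{Ra} A. Ranjan, \emph{Riemannian submersions of compact simple Lie groups with connected totally geodesic fibres}, Math. Z. \textbf{191} (1986), 239--246.

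\bibitem{Sc} J. Scott, \emph{A torsion-free Milnor--Moore theorem}, J. London Math. Soc. \textbf{67} (2003), 805--816; arXiv:math/0103223.

\bibitem{Sp} L. Speran\c{c}a, \emph{Totally geodesic Riemannian foliations on compact Lie groups}, arXiv:1703.09577.

\bibitem{To1} B. Totaro, \emph{Cheeger manifolds and the classification of biquotients}, J. Differential Geom. \textbf{61} (2002), 397--451.

\bibitem{To2} B. Totaro, \emph{Complexifications of nonnegatively curved manifolds}, J. Eur. Math. Soc. \textbf{5} (2003), 69--94.

\end{thebibliography}

\end{document}
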